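\documentclass[11pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\alph{enumi})}

\def\C{\mathbb{C}}
\def\N{\mathbb{N}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\PP{\mathbb{P}}
\def\Qb{\overline{\mathbb{Q}}}
\def\Gm{\mathbb{G}_{\mathrm m}}
\def\OS{\mathcal{O}_S}
\def\ba{\mathbf{a}}
\def\be{\mathbf{e}}
\def\bp{\mathbf{p}}

\begin{document}

\title[Integral points on covers of tori]{$S$-units of rank one and integral points on ramified covers of tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

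\begin{abstract}
Let $X$ be a variety of log general type over a number field which admits a generically finite morphism to a split torus. We prove the Lang--Vojta conjecture for $X$ over every ring of $S$-integers whose unit group has rank at most one, such as $\Z[1/p]$ or the ring of integers of a real quadratic field. The main step is a Hilbert irreducibility theorem at the points $(b^{a_1},\dots,b^{a_n})$, in which the exceptional exponents lie on finitely many hyperplanes. For $n=1$ this is a theorem of D\`ebes. In several variables, the method of Corvaja and Zannier needs exponents of comparable size, and we require no such condition.
\end{abstract}

\subjclass[2020]{Primary 11G35, 11D61; Secondary 11J87, 12E25}
\keywords{Integral points, Lang--Vojta conjecture, Hilbert irreducibility, Product Theorem}

\maketitle

\section{Introduction}
By Siegel's theorem, a smooth curve which is a ramified finite cover of $\Gm$ has only finitely many integral points. In higher dimension, the Lang--Vojta conjecture predicts that the $S$-integral points of a variety of log general type are never Zariski dense, see \cite[Chapter 14]{BG}. For subvarieties of $\Gm^n$ this follows from a theorem of Laurent \cite{Laurent}. For ramified covers of $\Gm^n$ it is open as soon as $n\geq 2$. These covers include the complement of a conic and two lines in $\PP^2$, one of the simplest unsolved cases of the conjecture, see \cite[\S1.2]{FMZ}. Analogues over function fields were proved by Corvaja and Zannier \cite{CZ08} and by Fuchs, Mantova and Zannier \cite{FMZ}.

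Over number fields the problem is already difficult when the unit group has rank one. It then concerns equations
\begin{equation}\label{eq:main}
F(b^{a_1},\dots,b^{a_n},y)=0
\end{equation}
in integers $a_1,\dots,a_n$ and an element $y$ of a given number field. Ghioca and Scanlon were led to equations of this type by the dynamical Mordell--Lang problem in positive characteristic, see \cite{FMZ,CGSZ}. In 2005, Corvaja and Zannier \cite{CZ05} used the Subspace Theorem to treat the solutions for which $y$ is given by a power series in powers of $b$ whose exponents all have the same order of magnitude. Together with further arguments, this gave their theorem on perfect powers with four non-zero binary digits \cite{CZ13}. The recent results of Wang and Xiao \cite{WX} on an arbitrary number of digits also assume that a gap between the exponents is proportional to the largest one. In this paper, we treat \eqref{eq:main} for every $F$ and with no condition on the exponents.
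\smallskip

Throughout, $K\subseteq\Qb$ is a number field, $S$ is a finite set of places of $K$ containing the Archimedean ones, and $b\in K^\times$ is not a root of unity. Varieties are quasi-projective and geometrically integral. The $S$-integral points of a variety are the $\OS$-points of an arbitrary fixed model of finite type over $\OS$. Our main theorem is the following:

\begin{theorem}\label{thm:LV}
Suppose that $\OS^\times$ has rank at most one, i.e. $|S|\leq 2$. Let $X$ be a smooth variety of log general type and of positive dimension over $K$. Suppose that there is a $K$-morphism $X\to\Gm^n$ which is generically finite onto its image. Then the $S$-integral points of $X$ are not Zariski dense.
\end{theorem}

For finite morphisms we can describe the Zariski closure, as Laurent's theorem does for closed immersions.

\begin{theorem}\label{thm:ML}
Let $\pi\colon X\to\Gm^n$ be a finite morphism over $K$, and let $\Gamma\subseteq (K^\times)^n$ be a finite union of cosets of $(b^\Z)^n$. Let $W$ be an irreducible component of the Zariski closure of $X(K)\cap\pi^{-1}(\Gamma)$. Then the normalization of $W_{\Qb}$ is a torus, possibly trivial, on which $\pi$ is a homomorphism followed by a translation.
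\end{theorem}

Both theorems come from an irreducibility statement. For $\ba\in\Z^n$ we write $b^{\ba}:=(b^{a_1},\dots,b^{a_n})$. A \emph{hyperplane} of $\Z^n$ is a set $\{\ba:\langle\mu,\ba\rangle=c\}$ with $0\neq\mu\in\Z^n$ and $c\in\Z$. We use the pull-back condition of Zannier \cite{Za}:

\begin{definition}
A polynomial $F\in K[x_1,\dots,x_n,Y]$ of positive degree in $Y$ satisfies \emph{(PB)} if $F(x_1^e,\dots,x_n^e,Y)$ is irreducible over $\Qb(x_1,\dots,x_n)$ for all $e\geq1$.
\end{definition}

\begin{theorem}\label{thm:HIT}
Suppose that $F\in K[x_1,\dots,x_n,Y]$ satisfies \emph{(PB)}. Then for all $\ba\in\Z^n$ outside a finite union of hyperplanes, $F(b^{\ba},Y)$ has degree $\deg_YF$ and is irreducible over $K$.
\end{theorem}

\begin{remark}
We comment on the scope of these results.
\begin{enumerate}
\item Theorem \ref{thm:LV} applies to $\Z[1/p]$ and to the rings of integers of real quadratic, complex cubic and totally complex quartic fields. Complements of $n+1$ hypersurfaces in $\PP^n$ are discussed in Section \ref{sec:examples}. In Theorems \ref{thm:ML} and \ref{thm:HIT} the field $K$ is arbitrary.
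\item For $n=1$, Theorem \ref{thm:HIT} was deduced from Siegel's theorem by D\`ebes \cite{De92}. For general $n$, Zannier \cite{Za} proved that irreducible specializations exist, and Bary-Soroker, Garzoni and Matei \cite{BGM} proved under the Generalized Riemann Hypothesis that they have density one. These two results allow a different base in each coordinate.
\item The polynomial $Y^2-x_1$ shows that (PB) cannot be replaced by irreducibility. Hyperplanes do occur: $Y^2-1-2^{a_1}-2^{a_2}$ is reducible for $a_2=2a_1-2$.
\item The proof does not determine the hyperplanes effectively. It also leaves open the conjecture for $|S|\geq3$, for instance the equation $y^2=1+2^{a_1}+3^{a_2}$.
\end{enumerate}
\end{remark}

Let us describe the proof. After a monomial change of variables, a root of $F$ becomes a convergent power series. Such expansions are basic in \cite{CZ05} and \cite{FMZ}. We bound the degree of its values from below with an auxiliary function which is small at one place, as in the work of Sprind\v zuk \cite{Sp}, Bombieri \cite{Bo} and D\`ebes \cite{De86} in one variable. This loses a constant factor. We remove the loss by working with $m$ solutions of rapidly increasing height, as in Roth's method. The exponents of the auxiliary function lie in a thin slab, which plays a role similar to that of the divisor in Vojta's proof of Mordell's conjecture \cite{Vo}, and which makes the constant independent of $m$. Faltings' Product Theorem \cite{Fa} supplies the non-vanishing.

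The main difficulty is that the exponents of a single solution can have different orders of magnitude. Differentiating the root with respect to a variable of small height then creates denominators as large as the variables of large height. We avoid these derivatives by replacing the root with several power series, one for each order of magnitude. In each of them, the variables of smaller height are fixed at their values and those of larger height are set to zero.

To pass from finite to generically finite morphisms, we also need the case of a birational morphism to a torus. In the appendix, we derive it from theorems of Evertse and Levin.

\section{Heights and zero estimates}
We collect the Diophantine tools used below. For a number field $L$, we normalize the absolute values $|\cdot|_w$ so that the product formula holds and $h(\alpha)=\sum_w\log\max(1,|\alpha|_w)$ is the absolute logarithmic height. For a tuple $\bp=(p_i)$ we put $|\bp|_w:=\max_i|p_i|_w$ and
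\[
h(\bp):=\sum_w\log\max(1,|\bp|_w).
\]
The height of a polynomial or a matrix is that of its tuple of coefficients. This height is at least the projective height, and equals it when some entry is $1$.

Let $\C_v$ be $\C$ or $\C_p$, with its usual absolute value $|\cdot|$. For any embedding $L\subseteq\C_v$ and any $\alpha\in L^\times$ we have Liouville's inequality
\begin{equation}\label{eq:Liouville}
\bigl|\log|\alpha|\bigr|\leq[L:\Q]\,h(\alpha).
\end{equation}
We let $\N=\{0,1,2,\dots\}$, and $|\mu|$ denotes the sum of the entries of a multi-index $\mu$.

The first lemma is a standard gap principle, compare Lenstra \cite{Len}.

\begin{lemma}\label{lem:gap}
Let $G=\sum_{i=1}^sc_ix^{e_i}$ with $s\geq1$, $c_i\in\Qb^\times$ and integers $e_1>\dots>e_s$. If $G(b)=0$, then $s\geq2$ and
\[
(e_1-e_2)\,h(b)\leq h(G)+\log s.
\]
\end{lemma}
\begin{proof}
Clearly $s\geq2$. For every place $w$ of a number field containing $b$ and the $c_i$, we have
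\[
|c_1|_w\max(1,|b|_w)^{e_1-e_2}\leq\max(1,|s|_w)\,|G|_w.
\]
This is trivial if $|b|_w\leq1$, and otherwise it follows from $c_1b^{e_1-e_2}=-\sum_{i\geq2}c_ib^{e_i-e_2}$. Now take the product over all $w$.
\end{proof}

We use Siegel's lemma in the form of Bombieri and Vaaler \cite{BV}, see also \cite[\S2.9]{BG}.

\begin{lemma}\label{lem:Siegel}
Let $A$ be a matrix over a number field $L$ with $U$ columns and at most $U/2$ rows. Then there is a non-zero $\bp\in L^U$ with $A\bp=0$ and
\[
h(\bp)\leq h(A)+\log U+c_L,
\]
where $c_L$ depends only on $L$.
\end{lemma}

Our zero estimate is the Product Theorem \cite[\S3]{Fa}. Explicit versions are due to Evertse \cite[Corollary]{Ev95} and R\'emond \cite{Re}.

\begin{theorem}[Faltings]\label{thm:product}
Let $t\geq2$, let $Z_1,\dots,Z_t$ be blocks of $n_1,\dots,n_t$ variables, and let $0<\sigma\leq1$. There is a constant $c=c(n_1,\dots,n_t,\sigma)$ with the following property. Let $\delta_1,\dots,\delta_t$ be positive integers with $\delta_l\geq c\,\delta_{l+1}$ for $l<t$. Let $0\neq Q\in\Qb[Z_1,\dots,Z_t]$ have degree at most $\delta_l$ in $Z_l$. Suppose that $\xi=(\xi_1,\dots,\xi_t)$ is an algebraic point with
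\[
\partial^\kappa Q(\xi)=0\qquad\text{whenever}\qquad\sum_{l=1}^t\frac{|\kappa_l|}{\delta_l}\leq\sigma.
\]
Then there are an index $l$ and a non-zero $G\in\Qb[Z_l]$ such that
\[
G(\xi_l)=0,\qquad\deg G\leq c,\qquad\delta_l\,h(G)\leq c\,\bigl(h(Q)+\delta_1+\dots+\delta_t\bigr).
\]
\end{theorem}

In the references, the conclusion is that $\xi$ lies in a proper subvariety $V_1\times\dots\times V_t$ of $\PP^{n_1}\times\dots\times\PP^{n_t}$ whose factors satisfy such bounds for their degrees and heights. To obtain $G$, choose $V_l\neq\PP^{n_l}$ and take one of the non-zero equations of $V_l$ derived from its Chow form. These equations have bounded degree and projective height at most $h(V_l)+O(1)$.

\section{Exponent vectors and monomial coordinates}
In this section, we choose coordinates on the torus which are adapted to a given sequence of exponents.

\begin{definition}
A sequence $(\ba_j)_j$ in $\Z^n$ is \emph{generic} if $|\langle\mu,\ba_j\rangle|\to\infty$ for every non-zero $\mu\in\Z^n$. It is \emph{graded} if all entries $a_{j,i}$ are positive and there is a partition $\{1,\dots,n\}=I_1\sqcup\dots\sqcup I_r$ such that, with $H_{j,k}:=\min_{i\in I_k}a_{j,i}$, the following hold as $j\to\infty$:
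\begin{enumerate}
\item $H_{j,1}\to\infty$, and $H_{j,k+1}/H_{j,k}\to\infty$ for $1\leq k<r$;
\item for each $k$, the ratios $a_{j,i}/H_{j,k}$ with $i\in I_k$ converge to real numbers which are linearly independent over $\Q$.
\end{enumerate}
\end{definition}

A graded sequence is generic, as one sees from the last block in which $\mu$ is non-zero. There are only countably many hyperplanes, so a subset of $\Z^n$ which is not covered by finitely many of them contains a generic sequence. Since $h(b)>0$, Lemma \ref{lem:gap} gives:

\begin{corollary}\label{cor:generic}
If $(\ba_j)_j$ is generic and $\Delta$ is a non-zero Laurent polynomial over $\Qb$, then $\Delta(b^{\ba_j})\neq0$ for all large $j$.
\end{corollary}

The next lemma is a variant of the Perron transformations used in local uniformization.

\begin{lemma}\label{lem:coordinates}
Let $(\ba_j)_j$ be generic and let $\Delta$ be a non-zero Laurent polynomial. After passing to a subsequence, there are an isogeny $\psi\colon\Gm^n\to\Gm^n$, a root $b_1$ of $b$ and a graded sequence $(\ba'_j)_j$ such that $\psi(b_1^{\ba'_j})=b^{\ba_j}$ for all $j$, and $\Delta\circ\psi$ is a Laurent monomial times a polynomial with non-zero constant term.
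\end{lemma}
\begin{proof}
Let $V\neq0$ be a subspace of $\Q^n$, and let $M_j$ be the maximum of $|\langle\mu,\ba_j\rangle|$ over a fixed basis of $V$. Along a subsequence, $\ell(\mu):=\lim_j\langle\mu,\ba_j\rangle/M_j$ exists for all $\mu\in V$ and defines a non-zero $\Q$-linear map $V\to\R$. We apply this to $\Q^n$, then to the kernel of $\ell$, and so on. This gives a flag
\[
0=V_0\subsetneq V_1\subsetneq\dots\subsetneq V_r=\Q^n,
\]
numbers $M_{j,k}$, and maps $\ell_k\colon V_k\to\R$ with kernel $V_{k-1}$. We have $M_{j,1}\to\infty$ and $M_{j,k+1}/M_{j,k}\to\infty$. Call $\mu\in V_k\setminus V_{k-1}$ positive if $\ell_k(\mu)>0$. This makes $\Q^n$ a totally ordered group. Let $\mu_0$ be the least exponent occurring in $\Delta$, and let $\Sigma$ be the set of differences $\mu-\mu_0$, where $\mu$ runs over the other exponents of $\Delta$.

We construct, by induction on $k$, positive vectors $\chi_i\in V_k$, $i\in I_k$, which give a basis of $V_k/V_{k-1}$, such that the elements of $\Sigma\cap V_k$ have non-negative coordinates in the basis $(\chi_i)_{i\in I_1\cup\dots\cup I_k}$. In $(V_k/V_{k-1})\otimes\R$, the rays through the elements of $\Sigma_k:=\Sigma\cap(V_k\setminus V_{k-1})$ meet the affine hyperplane $\ell_k=1$ in a finite set. Enclose this set in the interior of a simplex of that hyperplane, approximate the vertices by rational vectors, and lift these to $V_k$. We obtain positive vectors $\chi_i$, $i\in I_k$, whose coefficients in every element of $\Sigma_k$ are strictly positive. Now subtract from each of them a large multiple of the sum of the earlier basis vectors. This does not change $\ell_k(\chi_i)$, and it makes the remaining coordinates of the elements of $\Sigma_k$ positive as well.

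After dividing all $\chi_i$ by a positive integer, every $\mu\in\Z^n$ has an integral coordinate vector $c(\mu)$. Define $\psi$ by $\psi(Z)^\mu=Z^{c(\mu)}$. Then $\Delta\circ\psi$ has the required form. Choose $e\geq1$ with $e\chi_i\in\Z^n$ for all $i$, choose $b_1$ with $b_1^e=b$, and put $a'_{j,i}:=e\langle\chi_i,\ba_j\rangle$. Then $\psi(b_1^{\ba_j'})=b^{\ba_j}$. For $i\in I_k$ we have $a'_{j,i}/M_{j,k}\to e\,\ell_k(\chi_i)>0$, and these limits are linearly independent over $\Q$ because $\ker\ell_k=V_{k-1}$. Hence $(\ba'_j)_j$ is graded after discarding finitely many terms.
\end{proof}

We will combine this with Abhyankar's lemma, see \cite[Expos\'e XIII, \S5]{SGA1}.

\begin{lemma}\label{lem:Abhyankar}
Let $W\to\mathbb{A}^n$ be a finite surjective morphism of degree $d$ from a normal variety over $\Qb$. Suppose that, over a neighbourhood of the origin, it is \'etale outside the coordinate hyperplanes. Then the normalization of its pull-back along $(z_1,\dots,z_n)\mapsto(z_1^{d!},\dots,z_n^{d!})$ is \'etale over the origin.
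\end{lemma}

\section{Values of algebraic power series}
This section contains the Diophantine part of the paper. We prove the following case of Theorem \ref{thm:HIT}:

\begin{theorem}\label{thm:local}
Let $Z$ be a tuple of $n$ variables. Let $F\in K[Z,Y]$ be irreducible and monic in $Y$, with $F(0,0)=0$ and $\partial_YF(0,0)\neq0$. If $(\ba_j)_j$ is graded, then $F(b^{\ba_j},Y)$ is irreducible over $K$ for all large $j$.
\end{theorem}

We begin with a form of Eisenstein's theorem. Let $\delta\geq1$ be an integer. We say that a power series $\phi$ in variables $T$ over a number field $L$ has \emph{$\delta$-size at most $s$} if there are real numbers $A_w\geq1$ with $\sum_w\log A_w\leq s$ such that
\[
\bigl|\text{coefficient of $T^\alpha$ in $\phi^e$}\bigr|_w\leq A_w^{|\alpha|+1}
\]
for all places $w$, all $\alpha$ and all $0\leq e\leq\delta$. This property is preserved when $L$ is enlarged.

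\begin{lemma}\label{lem:Eisenstein}
Let $G\in L[T_1,\dots,T_n,Y]$ have total degree at most $\delta$, and let $y\in L$ be a simple root of $G(0,Y)$. Let $\phi\in L[[T]]$ be the unique series with $\phi(0)=y$ and $G(T,\phi)=0$. Then $\phi$ has $\delta$-size at most $C(1+h(G)+h(y))$, where $C$ depends only on $n$ and $\delta$.
\end{lemma}
\begin{proof}
Put $\Theta(T,Y):=Y-G(T,y+Y)/\partial_YG(0,y)$. Then $h(\Theta)\ll_{n,\delta}1+h(G)+h(y)$, every monomial $T^\beta Y^i$ of $\Theta$ satisfies $2|\beta|+i\geq2$, and $\phi-y=\Theta(T,\phi-y)$. By induction on $|\alpha|\geq1$, the coefficient of $T^\alpha$ in $\phi$ is a universal polynomial in the coefficients of $\Theta$, of degree at most $2|\alpha|-1$ and with coefficients in $\N$. The sum of its coefficients is its value when all admissible coefficients of $\Theta$ are $1$. By the complex implicit function theorem, this sum is at most $C_*^{|\alpha|}$ for an integer $C_*=C_*(n,\delta)$. Hence the coefficient of $T^\alpha$ in $\phi$ is bounded at $w$ by $B_w^{|\alpha|+1}$, where
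\[
B_w:=\max(1,|C_*|_w)\max(1,|y|_w)\max(1,|\Theta|_w)^2.
\]
The coefficient of $T^\alpha$ in $\phi^e$ is a sum of at most $2^{\delta|\alpha|}$ products, each bounded by $B_w^{|\alpha|+e}$. So we can take $A_w:=(\max(1,|2|_w)B_w)^\delta$.
\end{proof}

For the rest of the section, let $F$ and $(\ba_j)_j$ be as in Theorem \ref{thm:local}. Size will mean $\delta$-size with $\delta=\deg F$. Since $b$ is not a root of unity, we can fix an embedding $\Qb\subseteq\C_v$ with $|b|<1$. Let $g\in K[[Z]]$ be the series with $g(0)=0$ and $F(Z,g)=0$. It converges near the origin, so we can fix $0<\rho\leq1$ such that
\[
\|g\|\leq1,\qquad\text{where}\qquad\Bigl\|\sum_\alpha\phi_\alpha Z^\alpha\Bigr\|:=\sum_\alpha|\phi_\alpha|\rho^{|\alpha|}.
\]
The norm $\|\cdot\|$ is submultiplicative.

Write $Z=(Z_1,\dots,Z_r)$ for the blocks of variables given by $I_1,\dots,I_r$. For $0\leq k\leq r$ we put
\[
g_k:=g(Z_1,\dots,Z_k,0,\dots,0),\qquad R_k:=K[Z_1,\dots,Z_k,g_1,\dots,g_k].
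\]
The ring $R_k$ is a finite module over $K[Z_1,\dots,Z_k]$. Let $E_k$ be its field of fractions, and define
\[
d_k:=[E_k:E_{k-1}(Z_k)]\leq\deg_YF,\qquad d:=d_1\cdots d_r=[E_r:K(Z)].
\]
Now let $\xi=(\xi_1,\dots,\xi_r):=b^{\ba_j}$, with $j$ so large that all coordinates of $\xi$ have absolute value at most $\rho/2$. We drop $j$ from the notation and write $H_k:=H_{j,k}$ and $H_0:=1$. We define
\[
\gamma_k(Z_k):=g(\xi_1,\dots,\xi_{k-1},Z_k,0,\dots,0),\qquad\eta_k(T_k):=\gamma_k\bigl(\xi_k(1+T_k)\bigr),
\]
where $T_k$ is a new block of variables and the product is taken coordinatewise. Note that $\|\gamma_k\|\leq1$. Finally, let
\[
y_k:=g_k(\xi),\qquad K_\xi:=K(y_1,\dots,y_r).
\]
The $y_k$ are algebraic, and evaluation at $\xi$ is a surjective ring homomorphism $R_r\to K_\xi$.

\begin{lemma}\label{lem:series}
There is a constant $C_0$ such that for all large $j$ and all $1\leq k\leq r$:
\begin{enumerate}
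\item $\gamma_k$ and $\eta_k$ have coefficients in $K_\xi$, and their sizes are at most $C_0H_{k-1}$ and $C_0H_k$, respectively;
\item $\gamma_k$ is integral over $\Qb[Z_k]$ and has degree exactly $d_k$ over $\Qb(Z_k)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) For $0\leq k\leq r$, the number $y_k$ is a root of the monic polynomial $F(\xi_1,\dots,\xi_k,0,Y)$, which has height $O(H_k)$. Hence $h(y_k)=O(H_k)$. This root is simple for large $j$, because $(\xi_1,\dots,\xi_k,0,y_k)$ tends to the origin. Now apply Lemma \ref{lem:Eisenstein} to $F(\xi_1,\dots,\xi_{k-1},Z_k,0,Y)$ with the root $y_{k-1}$, and to $F(\xi_1,\dots,\xi_{k-1},\xi_k(1+T_k),0,Y)$ with the root $y_k$. These polynomials have heights $O(H_{k-1})$ and $O(H_k)$.

(b) Let $F_k$ be the monic minimal polynomial of $g_k$ over $E_{k-1}(Z_k)$. By Gauss's lemma it lies in $E_{k-1}[Z_k,Y]$ and divides $F(Z_1,\dots,Z_k,0,Y)$ there. Setting $Z_k=0$, we see that $g_{k-1}$ is a root of $F_k(0,Y)$, and this root is simple since $\partial_YF(0,0)\neq0$. So the irreducible hypersurface $F_k=0$ over $E_{k-1}$ has a smooth rational point, and $F_k$ is absolutely irreducible.

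By the Bertini--Noether theorem \cite[Proposition 9.4.3]{FJ}, there is a non-zero $\Delta\in R_{k-1}$ such that $\Delta F_k$ has coefficients in $R_{k-1}$, and such that $F_k$ stays absolutely irreducible under every homomorphism $R_{k-1}\to\Qb$ which does not annihilate $\Delta$. By integrality, we may replace $\Delta$ with a non-zero multiple lying in $K[Z_1,\dots,Z_{k-1}]$. Corollary \ref{cor:generic} gives $\Delta(\xi)\neq0$ for large $j$. Evaluating the coefficients of $F_k$ at $\xi$, we obtain an absolutely irreducible polynomial which is monic of degree $d_k$ in $Y$ and has $\gamma_k$ as a root.
\end{proof}

The following proposition is the heart of the proof.

\begin{prop}\label{prop:degree}
We have $[K_\xi:K]\geq d$ for all large $j$.
\end{prop}
\begin{proof}
Assume the contrary. Passing to a subsequence, we may suppose that $[K_\xi:K]\leq d-1$ and that Lemma \ref{lem:series} applies for all $j$. In particular $d\geq2$.
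\smallskip

\textit{Step \textbf{1}: Choice of the parameters.}
Put $\tau:=-\log|b|>0$. We choose a positive integer $C_1$ and then an integer $m\geq2$ such that
\begin{equation}\label{eq:parameters}
C_1\tau\geq[K:\Q]\bigl(h(b)+C_0\bigr)+1,\qquad B:=C_1(d-1)^m\leq\frac{d^m}{8}.
\end{equation}
Next we choose a positive integer $N$ so large that
\begin{equation}\label{eq:N}
(N+B)^{mn}-N^{mn}\leq2B\bigl((N+1)^{mn}-N^{mn}\bigr).
\end{equation}

Let $\lambda$ be a large real number. We take $m$ terms of the sequence, with indices $\lambda\leq j_1<\dots<j_m$, and give each of them its own set of $n$ variables. Listing the $r$ blocks of the first term, then those of the second, and so on, we get $t:=mr$ blocks. From now on,
\[
Z_l,\quad T_l,\quad\xi_l,\quad H_l,\quad d_l,\quad\gamma_l,\quad\eta_l\qquad(1\leq l\leq t)
\]
denote the objects attached to the $l$th block. We write $\ba\in\Z^{mn}$ for the concatenation of the $m$ exponent vectors, and $Z$, $T$ and $\xi=b^{\ba}$ for the full tuples. Thus $d_1\cdots d_t=d^m$. Since the sequence is graded, we can choose the indices so that, with $H_0=1$,
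\begin{equation}\label{eq:separation}
H_l\geq\lambda H_{l-1}\qquad(1\leq l\leq t).
\end{equation}
In particular, $\lambda|\mu|\leq\sum_l|\mu_l|H_l\leq\langle\mu,\ba\rangle$ for all $\mu=(\mu_1,\dots,\mu_t)\in\N^{mn}$. Let $L$ be the compositum of the fields $K_\xi$ attached to the $m$ terms. Then
\begin{equation}\label{eq:degL}
[L:\Q]\leq[K:\Q](d-1)^m.
\end{equation}
The series $\gamma_l$ and $\eta_l$ are defined over $L$, and they still have sizes at most $C_0H_{l-1}$ and $C_0H_l$ in the new numbering.

Finally, let $D$ be a common multiple of $H_1,\dots,H_t$ which is sufficiently large in terms of all previous choices. The constants in $O(\cdot)$ below may depend on $F$, $K$, $b$, the sequence, $m$, $B$ and $N$. They do not depend on $\lambda$, on $j_1,\dots,j_m$, or on $D$.
\smallskip

\textit{Step \textbf{2}: Construction of an auxiliary series.}
For $\be=(e_1,\dots,e_t)$ with $0\leq e_l<d_l$, put $\gamma^{\be}:=\prod_l\gamma_l(Z_l)^{e_l}$. We consider
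\[
\Phi:=\sum_{\be}P_{\be}(Z)\gamma^{\be}=\sum_{\mu\in\N^{mn}}q_\mu Z^\mu,\qquad P_{\be}:=\sum_{\substack{\mu\in\N^{mn}\\ ND\leq\langle\mu,\ba\rangle<(N+1)D}}p_{\mu,\be}Z^\mu,
\]
with a vector $\bp=(p_{\mu,\be})$ of $U$ unknowns in $L$. We claim that there is a choice $\bp\neq0$ such that
\begin{equation}\label{eq:aux}
q_\mu=0\ \text{ for }\ \langle\mu,\ba\rangle<(N+B)D,\qquad h(\bp)+\log U=O(D/\lambda).
\end{equation}
The equations with $\langle\mu,\ba\rangle<ND$ hold automatically. For fixed $\ba$, the number of $\mu\in\N^{mn}$ with $\langle\mu,\ba\rangle<x$ is asymptotic to a positive constant times $x^{mn}$. As $D\to\infty$, the number of remaining equations divided by $U$ therefore tends to
\[
\frac{(N+B)^{mn}-N^{mn}}{d^m\bigl((N+1)^{mn}-N^{mn}\bigr)}\leq\frac{2B}{d^m}\leq\frac14,
\]
by \eqref{eq:parameters} and \eqref{eq:N}. Each non-zero entry of the matrix of this linear system is the coefficient of a monomial $Z^\alpha$ in some $\gamma^{\be}$, with $\langle\alpha,\ba\rangle<BD$. For such $\alpha$ we have $|\alpha_l|\leq BD/H_l$. By the bounds for the sizes and \eqref{eq:separation}, the matrix has height at most
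\[
\sum_{l=1}^t\Bigl(1+\frac{BD}{H_l}\Bigr)C_0H_{l-1}=O(D/\lambda).
\]
Since $\log U+c_L\leq D/\lambda$ for large $D$, the claim follows from Lemma \ref{lem:Siegel}.
\smallskip

\textit{Step \textbf{3}: The series $\Phi$ vanishes to high order at $\xi$.}
The substitution $Z=\xi(1+T)$ is a ring homomorphism from the series of finite norm to $\C_v[[T]]$. Write
\[
\Phi\bigl(\xi(1+T)\bigr)=b^{ND}\sum_\kappa\beta_\kappa T^\kappa.
\]
We claim that, if $\lambda$ is large enough,
\begin{equation}\label{eq:vanishing}
\beta_\kappa=0\qquad\text{whenever}\qquad\sum_{l=1}^t|\kappa_l|H_l\leq D.
\end{equation}
Fix such a $\kappa$. The number $\beta_\kappa$ is the coefficient of $T^\kappa$ in
\[
\sum_{\mu,\be}p_{\mu,\be}\,b^{\langle\mu,\ba\rangle-ND}\,(1+T)^\mu\prod_{l=1}^t\eta_l(T_l)^{e_l},
\]
so it lies in $L$. In this sum the exponent of $b$ is between $0$ and $D$. The coefficients of $(1+T)^\mu$ are non-negative integers with sum $2^{|\mu|}\leq2^{(N+1)D/\lambda}$. Estimating at each place of $L$, we get
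\begin{equation}\label{eq:height-beta}
\begin{split}
h(\beta_\kappa)&\leq h(\bp)+\log U+Dh(b)+\frac{(N+1)D}{\lambda}\log2+C_0\sum_{l=1}^t(|\kappa_l|+1)H_l\\
&\leq\bigl(h(b)+C_0\bigr)D+O(D/\lambda).
\end{split}
\end{equation}

We now estimate $\beta_\kappa$ in $\C_v$. Since $\|\gamma^{\be}\|\leq1$ and $\rho\leq1$, it follows from \eqref{eq:Liouville}, \eqref{eq:degL} and \eqref{eq:aux} that
\[
\log\|\Phi\|\leq\log U+[L:\Q]h(\bp)=O(D/\lambda).
\]
For large $\lambda$ we have $(2/\rho)^{1/\lambda}|b|<1$. Using $|\mu|\leq\langle\mu,\ba\rangle/\lambda$ and the vanishing in \eqref{eq:aux}, we obtain
\[
|b^{ND}\beta_\kappa|\leq\sum_\mu|q_\mu|\,2^{|\mu|}\,|b|^{\langle\mu,\ba\rangle}\leq\|\Phi\|\Bigl((2/\rho)^{1/\lambda}|b|\Bigr)^{(N+B)D}.
\]
Suppose that $\beta_\kappa\neq0$. Then $\log|\beta_\kappa|\leq-B\tau D+O(D/\lambda)$. Comparing this with \eqref{eq:height-beta} by means of \eqref{eq:Liouville} and \eqref{eq:degL}, we find
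\[
C_1(d-1)^m\tau\leq[K:\Q](d-1)^m\bigl(h(b)+C_0\bigr)+O(1/\lambda).
\]
For large $\lambda$ this contradicts \eqref{eq:parameters}, and \eqref{eq:vanishing} follows.
\smallskip

\textit{Step \textbf{4}: Passage to a polynomial.}
Let $\mathcal A:=\Qb[Z][\gamma_1,\dots,\gamma_t]$. It is a subring of $\Qb[[Z]]$, hence a domain, and its elements have finite norm. The rings $\Qb[Z_l][\gamma_l]$ consist of series in disjoint sets of variables, so $\mathcal A$ is their tensor product over $\Qb$. By Lemma \ref{lem:series}(b), $\mathcal A$ is a free $\Qb[Z]$-module of rank $d^m$ with basis $(\gamma^{\be})_{\be}$. In particular $\Phi\neq0$.

Let $Q\in\Qb[Z]$ be the determinant of multiplication by $\Phi$ on $\mathcal A$. Then $Q\neq0$, and $Q\in\Phi\mathcal A$ by the Cayley--Hamilton theorem. The series in $T$ whose coefficients vanish in the range \eqref{eq:vanishing} form an ideal. Hence
\begin{equation}\label{eq:indexQ}
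\partial^\kappa Q(\xi)=0\qquad\text{whenever}\qquad\sum_{l=1}^t|\kappa_l|H_l\leq D.
\end{equation}
Moreover, $Q$ is a form of degree $d^m$ in the $P_{\be}$, whose coefficients are polynomials in $Z$ independent of $D$. So there is a number $c'$, depending on the chosen terms but not on $D$, such that
\[
\deg_{Z_l}Q\leq\frac{d^m(N+1)D}{H_l}+c',\qquad h(Q)\leq d^m\bigl(h(\bp)+\log U\bigr)+c'.
\]
Since $D$ is large, we conclude that
\begin{equation}\label{eq:Q}
\deg_{Z_l}Q\leq\delta_l:=\frac{d^m(N+2)D}{H_l},\qquad h(Q)+\delta_1+\dots+\delta_t=O(D/\lambda).
\end{equation}
\smallskip

\textit{Step \textbf{5}: The contradiction.}
Let $c$ be the constant of Theorem \ref{thm:product} for our $t$ blocks and $\sigma:=d^{-m}(N+2)^{-1}$. It does not depend on $\lambda$, so we may assume $\lambda\geq c$. By \eqref{eq:separation}, \eqref{eq:indexQ} and \eqref{eq:Q}, the theorem gives an index $l$ and a non-zero $G\in\Qb[Z_l]$ with
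\[
G(\xi_l)=0,\qquad\deg G\leq c,\qquad h(G)=O(H_l/\lambda).
\]
Write $\xi_l=b^{\mathbf u}$, where $\mathbf u$ is the $l$th block of $\ba$. Recall that $j_1\geq\lambda$. By condition (b) in the definition of a graded sequence, there is an $\epsilon>0$, depending only on $c$ and the sequence, such that for large $\lambda$
\[
|\langle\mu-\mu',\mathbf u\rangle|\geq\epsilon H_l
\]
for all distinct multi-indices $\mu,\mu'$ with $|\mu|,|\mu'|\leq c$. The polynomial $G(x^{\mathbf u})$ in one variable $x$ therefore has the same coefficients as $G$, and its exponents differ by at least $\epsilon H_l$. It vanishes at $b$, so Lemma \ref{lem:gap} and $H_l\geq\lambda$ give
\[
\epsilon H_l\,h(b)\leq h(G)+n\log(c+1)=O(H_l/\lambda).
\]
This is impossible for large $\lambda$, and the proposition is proved.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Let $d':=\deg_YF=[K(Z,g):K(Z)]$. Choose a basis $\omega_1,\dots,\omega_{d/d'}\in R_r$ of $E_r$ over $K(Z,g)$. Since $R_r$ is a finite $K[Z]$-module, there is a non-zero $\Delta\in K[Z]$ with
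\[
\Delta R_r\subseteq\sum_iK[Z,g]\,\omega_i.
\]
For large $j$ we have $\Delta(\xi)\neq0$, where $\xi=b^{\ba_j}$. Evaluation at $\xi$ then gives $[K_\xi:K(g(\xi))]\leq d/d'$. By Proposition \ref{prop:degree}, the root $g(\xi)$ of $F(\xi,Y)$ has degree at least $d'$ over $K$. Hence $F(\xi,Y)$ is irreducible.
\end{proof}

\section{Proof of the main results}
We first deduce the irreducibility theorem, and then the two statements on integral points.

\begin{proof}[Proof of Theorem \ref{thm:HIT}]
Let $d:=\deg_YF$. Suppose that the exceptional exponents are not covered by finitely many hyperplanes, and choose a generic sequence $(\ba_j)_j$ of them. They remain exceptional if we enlarge $K$.

Let $\Delta$ be the product of the leading coefficient and the discriminant of $F$ with respect to $Y$. Lemma \ref{lem:coordinates} gives an isogeny $\psi$, a root $b_1$ of $b$ and a graded sequence $(\ba_j')_j$. For every isogeny $\psi$ there is an isogeny $\psi'$ such that $\psi\circ\psi'$ is a power map. Hence, by (PB), the polynomial $F(\psi(Z),Y)$ is irreducible over $\Qb(Z)$. Let $y$ be a root of it, and let $W$ be the normalization of $\mathbb A^n$ in $\Qb(Z,y)$. By the form of $\Delta\circ\psi$, the morphism $W\to\mathbb A^n$ satisfies the hypothesis of Lemma \ref{lem:Abhyankar}. We compose $\psi$ with the $d!$th power map and replace $b_1$ by a $d!$th root of it. After this change, $W\to\mathbb A^n$ is \'etale over the origin, and it still has degree $d$.

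The fibre over the origin now consists of $d$ points. Choose a regular function $\theta$ on $W$ which takes $d$ distinct values on this fibre, one of them being $0$. Its characteristic polynomial $F^*\in\Qb[Z,Y]$ is monic of degree $d$ in $Y$, and these values are the roots of $F^*(0,Y)$. Thus $F^*(0,0)=0$ and $\partial_YF^*(0,0)\neq0$. Being a squarefree power of the minimal polynomial of $\theta$, the polynomial $F^*$ is irreducible.

Write $\theta=P(Z,y)$ with $P\in\Qb(Z)[Y]$, and enlarge $K$ so that it contains $b_1$ and the coefficients of $F^*$ and $P$. Then $F(\psi(Z),Y)$ divides $F^*(Z,P(Z,Y))$ in $K(Z)[Y]$. By Corollary \ref{cor:generic}, for large $j$ this relation can be specialized at $\xi:=b_1^{\ba_j'}$, and $F(\psi(\xi),Y)=F(b^{\ba_j},Y)$ has degree $d$. So for any root $y_0$ of $F(b^{\ba_j},Y)$, the field $K(y_0)$ contains a root of $F^*(\xi,Y)$. By Theorem \ref{thm:local}, applied with $b_1$, this last polynomial is irreducible over $K$ for large $j$. Hence $[K(y_0):K]\geq d$, and $\ba_j$ is not exceptional. This contradiction proves the theorem.
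\end{proof}

\begin{prop}\label{prop:factor}
Let $\pi\colon X\to\Gm^n$ be a morphism of varieties over $K$ which is generically finite onto its image, and let $\Gamma\subseteq(K^\times)^n$ be a finite union of cosets of $(b^\Z)^n$. Suppose that $X(K)\cap\pi^{-1}(\Gamma)$ is Zariski dense in $X$. Then, on the normalization $\widetilde X$ of $X_{\Qb}$, the morphism $\pi$ factors as
\[
\widetilde X\longrightarrow\mathbb T\longrightarrow\Gm^n,
\]
where $\mathbb T$ is a torus, the first map is a birational morphism, and the second is a homomorphism with finite kernel followed by a translation.
\end{prop}
\begin{proof}
We use induction on $n$, the case $n=0$ being trivial. Since $X$ is irreducible, the points above one of the cosets are already dense. After a translation we may assume $\Gamma=(b^\Z)^n$. We distinguish two cases according to the exponents $\ba$ with $b^{\ba}\in\pi(X(K))$.
\smallskip

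\textit{Case 1: The exponents lie in finitely many hyperplanes.} Then the points belonging to a single hyperplane $\langle\mu,\ba\rangle=c$ are dense, and we may take $\mu$ primitive. An automorphism of the torus, which preserves $\Gamma$, turns $x^\mu$ into the last coordinate. This coordinate of $\pi$ is then constant, and we apply the induction hypothesis to the other ones.
\smallskip

\textit{Case 2: They do not.} Then $\pi$ is dominant by Corollary \ref{cor:generic}. Let $y$ generate $K(X)$ over $K(x)=K(x_1,\dots,x_n)$, and let $F\in K[x,Y]$ be its minimal polynomial with denominators cleared. The number of irreducible factors of $F(x_1^e,\dots,x_n^e,Y)$ over $\Qb(x)$ is at most $\deg_YF$. Choose $e$ for which it is maximal. Then all these factors $F_1,\dots,F_s$ satisfy (PB). We take them in $K'[x,Y]$, where $K'$ is a finite extension of $K$ containing an $e$th root $b_1$ of $b$.

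The points of $X(K)\cap\pi^{-1}(\Gamma)$ at which $y$ is regular have dense image in $\Gm^n$. So there is an $i$ such that the points $b_1^{\ba}$ for which $F_i(b_1^{\ba},Y)$ has a root in $K'$ are Zariski dense. Their exponents are not covered by finitely many hyperplanes, and Theorem \ref{thm:HIT} gives $\deg_YF_i=1$. Hence $\Qb(X)$ embeds over $\Qb(x)$ into $\Qb(x_1^{1/e},\dots,x_n^{1/e})$. By Kummer theory, it is generated by the monomials $x^\mu$ with $\mu$ in a lattice $\Lambda$, where $\Z^n\subseteq\Lambda\subseteq\frac1e\Z^n$. These monomials are integral over $\Qb[x_1^{\pm1},\dots,x_n^{\pm1}]$, so they are regular on $\widetilde X$. They define the required morphism to the torus $\mathbb T$ with character group $\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ML}]
The set $W(K)\cap\pi^{-1}(\Gamma)$ is dense in $W$. In particular, $W$ is geometrically irreducible, and Proposition \ref{prop:factor} applies to it. The morphism $\widetilde W\to\mathbb T$ is birational, and it is finite because $\pi$ is. Since $\mathbb T$ is normal, it is an isomorphism.
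\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:LV}]
Let $\pi\colon X\to\Gm^n$ be the given morphism, and suppose that the $S$-integral points are dense. The coordinates of $\pi$ and their inverses are regular on $X$, so their values at the $S$-integral points have a common denominator. Hence these values lie in finitely many cosets of $\OS^\times$. As $\OS^\times$ has rank at most one, it is contained in finitely many cosets of $b^\Z$ for some $b\in K^\times$ which is not a root of unity. By Proposition \ref{prop:factor}, there is a birational morphism $X\to\Gm^{\dim X}$ over a finite extension of $K$. This contradicts Proposition \ref{prop:birational} of the appendix, which holds for all $K$ and $S$.
\end{proof}

\section{Complements of hypersurfaces and further examples}\label{sec:examples}
We give three applications. The first one contains the complement of a conic and two lines in general position. It needs no assumption on the singularities of the boundary.

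\begin{corollary}\label{cor:Pn}
Suppose that $|S|\leq2$. Let $D_0,\dots,D_n\subseteq\PP^n$ be hypersurfaces over $K$ with no common point over $\Qb$. If the reduced divisor $D:=D_0\cup\dots\cup D_n$ has degree at least $n+2$, then the $S$-integral points of $\PP^n\setminus D$ are not Zariski dense.
\end{corollary}
\begin{proof}
Taking powers of their equations, we can define the $D_i$ by forms $f_0,\dots,f_n$ of the same degree. The morphism $(f_0:\dots:f_n)\colon\PP^n\to\PP^n$ is finite, and it restricts to a finite morphism $\pi\colon\PP^n\setminus D\to\Gm^n$. If the integral points were dense, then $\pi$ would be \'etale by Theorem \ref{thm:ML}. The pull-back of $\frac{dx_1}{x_1}\wedge\dots\wedge\frac{dx_n}{x_n}$ would then have no zeros or poles outside $D$. It has a simple pole along every component of $D$, because each component maps finitely onto a coordinate hyperplane. So $-D$ would be a canonical divisor, and $\deg D=n+1$.
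\end{proof}

Together with a result of Fuchs, Mantova and Zannier, Theorem \ref{thm:ML} also gives an exceptional set which does not depend on the arithmetic data.

\begin{corollary}
Let $X$ be a normal variety over $\Qb$, and let $\pi\colon X\to\Gm^n$ be finite and surjective. Suppose that the branch locus of $\pi$ is not invariant under any subtorus of positive dimension. Then there is a proper closed subset $X_0\subseteq X$ such that, for every number field $K$ over which $X$ and $\pi$ are defined, and all $b$ and $\Gamma$ as in Theorem \ref{thm:ML}, the set $(X(K)\cap\pi^{-1}(\Gamma))\setminus X_0$ is finite.
\end{corollary}
\begin{proof}
Let $X_0$ be the Zariski closure of the union of the images of all non-constant morphisms $\Gm\to X$. By \cite[Corollary 1.4]{FMZ}, the hypothesis on the branch locus implies $X_0\neq X$. By Theorem \ref{thm:ML}, every component of positive dimension of the closure of $X(K)\cap\pi^{-1}(\Gamma)$ is the image of a torus under a finite morphism, so it lies in $X_0$.
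\end{proof}

\begin{example}
Fix $d\geq2$ and $k\geq1$. Then the polynomial
\[
Y^d+\sum_{i=0}^{d-1}\bigl(b^{a_{i,1}}+\dots+b^{a_{i,k}}\bigr)Y^i
\]
is irreducible over $K$ unless $(a_{i,j})\in\Z^{dk}$ lies on one of finitely many hyperplanes. To check (PB), replace each $b^{a_{i,j}}$ by $x_{i,j}^e$. The result has the form $x_{0,1}^e+G$, where $G=Yx_{1,1}^e+G'$ and $G'\neq0$ involves neither $x_{0,1}$ nor $x_{1,1}$. As a polynomial in $x_{1,1}$, $G$ is separable, so it has a simple irreducible factor. Eisenstein's criterion in the variable $x_{0,1}$ gives (PB), and Theorem \ref{thm:HIT} applies.
\end{example}

\appendix
\section{The birational case}
Here $K$ and $S$ are arbitrary. We prove the following statement, which was used in the proof of Theorem \ref{thm:LV}.

\begin{prop}\label{prop:birational}
Let $n\geq1$, and let $X$ be a smooth variety of log general type over $K$ with a birational morphism $\phi\colon X\to\Gm^n$. Then the $S$-integral points of $X$ are not Zariski dense.
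\end{prop}

It follows from two consequences of the Subspace Theorem. The first is due to Levin \cite{Levin}, and to Corvaja and Zannier for $n=2$; see \cite[Theorem 1.12(a)]{LW} for this formulation. The second is \cite[Theorem 1]{Ev84}.

\begin{theorem}[Levin]\label{thm:Levin}
Let $f_1,f_2\in K[x_1,\dots,x_n]$ be coprime and let $\epsilon>0$. For all $u\in(\OS^\times)^n$ outside a proper Zariski closed subset,
\[
\sum_{w\notin S}\log^+\frac{1}{\max(|f_1(u)|_w,|f_2(u)|_w)}\leq\epsilon\,h(u).
\]
\end{theorem}

\begin{theorem}[Evertse]\label{thm:Evertse}
Let $C>0$ and $0\leq\vartheta<1$. There are only finitely many points $P=(z_0:\dots:z_s)\in\PP^s(K)$ with $z_i\in\OS$ such that $z_0+\dots+z_s=0$, no proper non-empty subsum vanishes, and
\[
\prod_{i=0}^s\prod_{w\in S}|z_i|_w\leq C\,H(P)^{\vartheta}.
\]
Here $H$ is the multiplicative projective height.
\end{theorem}

\begin{proof}[Proof of Proposition \ref{prop:birational}]
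Let $U\subseteq\Gm^n$ be the domain of definition of $\phi^{-1}$. Then $\phi^{-1}$ identifies $U$ with an open subset of $X$. Let $f_1=\sum_\mu c_\mu x^\mu$ be a polynomial, not divisible by any variable, whose zero set $V$ in $\Gm^n$ is the union of the components of codimension one of $\Gm^n\setminus U$.

We first show that the exponents occurring in $f_1$ do not lie in a hyperplane. Otherwise $V$ is invariant under a one-dimensional subtorus $\mathbb T_1$. The image of $\Gm^n\setminus U$ in $\Gm^n/\mathbb T_1$ is then not dense, so $U$ contains a dense open subset of the form $\Gm\times U'$. The log Kodaira dimension $\bar\kappa$ does not decrease on passing to an open subset, and it is additive in products \cite[Chapter 11]{Ii}. This gives $\bar\kappa(X)\leq\bar\kappa(U')\leq n-1$, a contradiction. Consequently, there is a $c>0$ such that the point $(c_\mu u^\mu)_\mu$ has logarithmic projective height at least $c\,h(u)-O(1)$ for all $u\in(K^\times)^n$.

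Next, no generic point $\zeta$ of $V$ lies in $\phi(X)$. Indeed, a local ring of $X$ dominating the discrete valuation ring at $\zeta$ would be equal to it, and $\phi^{-1}$ would be defined at $\zeta$. So the constructible set $\phi(X)\cap V$ has codimension at least two. Hence some non-constant polynomial $f_2$ coprime to $f_1$ vanishes on it. By the Nullstellensatz, after replacing $f_2$ with a power, the function $(f_2/f_1)\circ\phi$ is regular on $X$.

Fix the set of $S$-integral points of $X$, and let $u$ run over their images with $f_1(u)\neq0$. After enlarging $S$, we may assume that the non-zero $c_\mu$ and the coordinates of all $u$ are $S$-units, and that $f_2(u)/f_1(u)\in\OS$. Then $|f_2(u)|_w\leq|f_1(u)|_w\leq1$ for $w\notin S$. Theorem \ref{thm:Levin} and the product formula give
\[
\sum_{w\in S}\log|f_1(u)|_w\leq\frac c2\,h(u)
\]
outside a proper closed subset. Enlarging this subset, we may assume that no non-empty subsum of $\sum_\mu c_\mu u^\mu$ vanishes. Theorem \ref{thm:Evertse} with $\vartheta=1/2$ now applies to the relation $\sum_\mu c_\mu u^\mu-f_1(u)=0$. It shows that $u^{\mu-\mu'}$ takes only finitely many values, for any two distinct exponents $\mu,\mu'$ of $f_1$. Hence the points $u$ are not Zariski dense, and neither are the $S$-integral points of $X$.
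\end{proof}

\end{document}
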